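\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\gs}{\mathfrak s}
\newcommand{\Dc}{\check D}
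\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Existence of zeros for period integrals]{Existence of zeros for period integrals and their derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve systems of polynomial equations in period integrals and their derivatives. For Calabi--Yau hypersurfaces of odd dimension $m\ge3$ in projective space, consider equations in the coefficients, the periods, and their derivatives of order at most $m-3$. If they are formally consistent for general coefficients, and their codimension is at most the number of moduli, then their solutions are dense. The same holds for even $m$, with one equation or one derivative fewer. The order $m-3$ is sharp. The result comes from a theorem on variations of Hodge structure with big monodromy, where the bound is an index of the Hodge--Riemann form. For an arbitrary polarized integral variation, we also determine the cohomology classes of the compact dual all of whose effective cycles meet the integral translates of the period image. One application is a Nullstellensatz for the ring of periods.
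\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the first questions about a special function is where it vanishes. For the Gauss hypergeometric function with real parameters, it was answered by Klein, Hurwitz and Van Vleck. In several variables, natural successors of this function are the period integrals of Calabi--Yau (CY) hypersurfaces, which satisfy GKZ systems \cite{GKZ} and tautological systems \cite{LY}. Given a differential operator $\delta$, Chen, Huang, Lian and Yau \cite{CHLY} considered the locus $\cN(\delta)$ where $\delta\gs$ vanishes for all periods $\gs$ at once. They proved that it is algebraic for homogeneous $\delta$, and non-empty in certain cases where the ambient space is $\PP^1$ or $\PP^2$.

That locus has one equation for each period. For quintic threefolds this means $204$ equations, against $101$ moduli. The classical question concerns an individual function, and its form in several variables is the following. {\it Does a consistent system of equations in periods and their derivatives have a solution, if there are no more equations than moduli?} In low dimension the answer is no. The period of an elliptic curve over a nonzero real cycle never vanishes, and neither does the period of a K3 surface over a real cycle of positive square. We show that the situation changes in dimension three, and we find how many derivatives can be allowed if the solutions are to be dense.

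\bigskip

Consider a polarized integral variation of Hodge structure of weight $m$ and rank $N$ on a smooth irreducible quasi-projective variety $S$. Let $\cH$ be its algebraic vector bundle and $F^\bullet$ the Hodge filtration. Let $H=H_\Z\otimes\C$ be a reference fibre, with polarization $Q$. The Hodge--Riemann form
\[h(x,y)=i^mQ(x,\bar y)\]
is Hermitian, and we write $(p,q)$ for its signature. The Hodge summands are $h$-orthogonal and definite, with alternating signs.

Parallel transport gives a multi-valued isomorphism $\Pi(b):\cH_b\to H$. In a geometric family, its coordinates are the integrals over a basis of cycles. Let $G$ be the identity component of the Zariski closure of the monodromy group, and $G^+$ the identity component of $G(\R)$. Let $\mu$ be the generic rank of the period map. Put $\eps=0$ for odd $m$ and $\eps=1$ for even $m$.

For a nonzero algebraic subbundle $E\subset\cH$, put
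\[X_E=\{(b,\varphi)\mid b\in S,\ \varphi:E_b\to H\text{ is linear, injective and preserves }Q\}.\]
This is the variety of matrices of maximal rank that satisfy Riemann's bilinear equalities for $E$. A system of polynomial equations in $b$ and the periods of $E$ defines a closed subvariety $Z\subset X_E$. Formal consistency for general $b$ means that $Z$ dominates $S$.

Let $\Gamma\subset\Aut(H_\R,Q)$ be a subgroup. A {\it $\Gamma$-solution} of $Z$ is a point of $Z$ of the form $(b,\gamma\Pi(b)|_E)$ with $\gamma\in\Gamma$. When $\Gamma$ is the monodromy group, this is just a common zero of the equations on the universal cover $\tilde S$. When $\Gamma=\Aut(H_\Z,Q)$, it is a solution for some integral marking. We say that the $\Gamma$-solutions are {\it dense over} an analytic open subset of $S$ if, for each non-empty simply connected open $U$ inside it and each branch of $\Pi$ on $U$, the $\Gamma$-solutions with $b\in U$ are Zariski dense in $Z$.

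Our main example is the space $B$ of smooth forms of degree $d\ge m+2$ on $\PP^{m+1}$, with $\cH$ the primitive cohomology. Here $\mu$ is the number of moduli. In the CY case $d=m+2$, the derivatives of order $\le r$ of the holomorphic form $\Omega$ span $F^{m-r}$ \cite{Gr}. Subvarieties of $X_{F^3}$ are then systems of equations in the coefficients, all the periods, and all their derivatives of order $\le m-3$. Sections 5 and 6 establish the following.

\begin{thm}\label{hyp}
Let $m\ge3$ and $d\ge m+2$, and let $\Gamma$ be the monodromy group of $B$. Let $Z\subset X_E$ be closed, irreducible and dominant over $B$. Suppose that
\begin{enumerate}
\item $E=F^3$ and $\codim Z\le\mu-\eps$, or
\item $m\ge4$, $E=F^4$ and $\codim Z\le\mu$.
\end{enumerate}
Then the $\Gamma$-solutions of $Z$ are dense over $B$.

On the other hand, if $d=m+2$, there is an irreducible $Z\subset X_{F^2}$ of codimension $\le2$, dominant over $B$, which has no $\Gamma$-solution over some non-empty open subset of $B$.
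\end{thm}

The threshold $F^3$ is explained by a general theorem, proved in Section 4. Let $L_b\subset H$ be the $h$-orthogonal complement of $\Pi(b)E_b$. Let $\kappa_E(b)$ be the smaller of the numbers of positive and of negative eigenvalues of $h|_{L_b}$. This is a lower semicontinuous function on $S$.

\begin{thm}\label{index}
Suppose that $G$ is the identity component of $\Aut(H,Q)$. Let $\Gamma$ be a lattice in $\Aut(H_\R,Q)$ which is Zariski dense in $\Aut(H,Q)$. Let $Z\subset X_E$ be closed, irreducible, dominant over $S$, and of codimension $k\le\mu$. Then the $\Gamma$-solutions of $Z$ are dense over the open set
\[\{b\in S\mid\kappa_E(b)\ge k+\eps\}.\]
\end{thm}

In odd weight, the bound by $\kappa_E(b)$ is optimal whenever $h$ is nondegenerate and indefinite on $E_b$ and $N\ge4$ (Proposition \ref{sharp}).

For equations involving only the Hodge filtration, no hypothesis on $G$ is needed. The period map $\Phi$ sends $\tilde S$ into an orbit $D$ of $G^+$, which is open in a flag variety $\Dc$ of $G$ \cite{CMP}. The Weil operator at a point $o\in D$ determines a maximal compact subgroup $K\subset G^+$. The {\it base cycle} $C=K\cdot o\subset D$ is a flag variety of $K_\C$.

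The $\Q$-simple factors $G_1,\dots,G_n$ of the adjoint group of $G$ give decompositions $\Dc=\prod\Dc_i$ and $C=\prod C_i$. For $I\subset\{1,\dots,n\}$, a subscript $I$ denotes the projection to the factors in $I$, and $\mu_I$ is the generic rank of $\Phi_I$. The $\Gamma$-solutions of a subvariety of $S\times\Dc$ are its points of the form $(b,\gamma\Phi(b))$. In Section 3 we obtain a B\'ezout theorem for period maps.

\begin{thm}\label{bezout}
Let $\Gamma\subset G^+$ be a lattice which is Zariski dense in $G$, and let $\beta\in H^{2k}(\Dc,\Z)$ be the class of an effective cycle. The following are equivalent.
\begin{enumerate}
\item Every effective cycle of class $\beta$ meets $\Gamma\Phi(\tilde S)$.
\item The restriction $\beta|_C$ has a nonzero K\"unneth component in $\bigotimes_iH^{2k_i}(C_i)$, for some $(k_i)$ with $\sum_{i\in I}k_i\le\mu_I$ for all $I$.
\end{enumerate}
If they hold, then every closed irreducible $Z\subset S\times\Dc$ whose general fibre has class $\beta$ has dense $\Gamma$-solutions over $S$.
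\end{thm}

For $\Q$-simple $G$, condition (2) says that $\beta|_C\ne0$ and $k\le\mu$. For hypersurfaces with $m\ge5$ and $d\ge m+2$, we will see that the lifted period image meets {\it every} subvariety of $\Dc$ of codimension $\le\mu$. Section 7 contains a Nullstellensatz for the ring of periods. It also shows that any $\mu$ of the equations defining $\cN(\delta)$ have a dense set of common zeros, whatever the order of $\delta$.

\bigskip

Statements of this kind are called existential closedness, after Zilber's conjecture for the exponential function \cite{Zi}. Aslanyan \cite{As} recently proved the version for the $j$-function on $\C\setminus\R$. There are partial results for $j$ with derivatives \cite{AEM} and for Shimura varieties \cite{EZ}. For general variations of Hodge structure, the closest results we know are the theorems on density of Hodge loci in \cite{ES} and \cite{KU}. They concern Mumford--Tate subdomains, moved by the dense group $G(\Q)$. Here the subvariety is arbitrary and the group is discrete. Theorem \ref{bezout} gives no solutions in positive codimension when $D$ is Hermitian symmetric, so it is complementary to \cite{As} and \cite{EZ}.

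Our plan is to degenerate the equations by the discrete group, solve the limiting equations, and deform the solution back. This is also the plan of \cite{As}. The use of Ax--Schanuel to make a solution stable goes back to \cite{AK} and \cite{ES}. We need the following form of that theorem.

\begin{thm}[{See \cite[Theorem A]{BCFN}}]\label{AS}
Let $P\to S$ be an algebraic principal bundle for a connected semisimple group $G$, with a flat connection whose Galois group is $G$. Let $\Sigma$ be an irreducible analytic germ in a horizontal leaf, with Zariski dense projection to $S$. Then the Zariski closure of $\Sigma$ has dimension at least $\dim\Sigma+\dim G$.
\end{thm}

The main difficulty is that we cannot compute the limiting equations. The new step, Proposition \ref{real}, shows that {\it any} equations of small enough codimension are compatible with the real structure.

\section{A degeneration criterion for zeros}

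\subsection{The period torsor}
In this section we assume that the monodromy group lies in $G^+$. This can be arranged by a finite \'etale cover of $S$. We fix a lattice $\Gamma\subset G^+$ which is Zariski dense in $G$.

The connection on $\cH$ has regular singularities. Hence the maps $g\Pi(b)$, for $g\in G$, form an algebraic principal $G$-bundle $P\to S$, with a flat connection whose Galois group is $G$ \cite{D1}. Fix a simply connected open $U\subset S$ and a branch of $\Pi$ on it. We identify $P|_U$ with $U\times G$ by $(b,g)\mapsto g\Pi(b)$. The local leaves are the sets where $g$ is constant.

A point of $S$ is {\it Hodge generic} if its Mumford--Tate group is the generic one. Such points form the complement of countably many proper subvarieties \cite{CDK}. By Andr\'e's theorem \cite{An}, the connected monodromy group of a variation is a normal $\Q$-subgroup of the derived group of its generic Mumford--Tate group. For $I\subset\{1,\dots,n\}$ put
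\[f_I:U\times G\to\Dc_I\times G_I,\qquad f_I(b,g)=(\Phi_I(b),g_I).\]

\begin{lem}\label{excess}
Let $W\subset P$ be a closed algebraic subset of pure dimension. Let $w=(b,g)\in W$, with $b\in U$ Hodge generic. Suppose that
\begin{equation}\label{broad}
\dim_w\big(W\cap f_I^{-1}(f_I(w))\big)\le\dim W-\dim G_I\qquad\text{for all }I.
\end{equation}
Then $\dim_w\big(W\cap(U\times\{g\})\big)\le\dim W-\dim G$.
\end{lem}

\begin{proof}
Let $\Sigma$ be an irreducible component of the germ of $W\cap(U\times\{g\})$ at $w$. Let $Y\subset W$ be its Zariski closure, and $S_1\subset S$ the Zariski closure of its projection. Since $b\in S_1$, the varieties $S_1$ and $S$ have the same generic Mumford--Tate group. So the connected monodromy group $G'$ of the smooth locus of $S_1$ is a normal $\Q$-subgroup of $G$. It is therefore the identity component of the kernel of $G\to G_I$, for some $I$.

Choose a connected finite \'etale cover $S'$ of this smooth locus whose monodromy lies in $G'$, and lift an open piece of $\Sigma$ to $P|_{S'}$. The Zariski closure of the leaf through this piece is a principal $G'$-bundle $P'$ over $S'$. Theorem \ref{AS}, applied to $P'$, gives
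\[\dim Y\ge\dim\Sigma+\dim G'.\]

The coordinate $g_I$ is locally constant on $P'$. The variation of Hodge structure on the Lie algebra of $G_I$ has trivial monodromy over $S'$, so it is constant by the theorem of the fixed part. Thus $\Phi_I$ is locally constant on $S'$. The image of $P'$ contains a dense Zariski open subset of $Y$, so $f_I$ is constant on the germ $(Y,w)$. By \eqref{broad}, $\dim Y\le\dim W-\dim G_I$. Since $\dim G'+\dim G_I=\dim G$, the lemma follows.
\end{proof}

\subsection{Limits of equations}
Fix a maximal $\R$-split torus $T\subset G$. Call a cocharacter $\lambda$ of $T$ {\it admissible} if it is nontrivial in every noncompact simple factor of $G^+$.

\begin{lem}\label{ergodic}
There is $u\in G^+$ such that, for every admissible $\lambda$ and every $\eta>0$, the set $\{\lambda(s)u\gamma\mid0<s<\eta,\ \gamma\in\Gamma\}$ is dense in $G^+$.
\end{lem}

\begin{proof}
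Let $G^{nc}$ be the product of the noncompact simple factors of $G^+$. By Moore's theorem \cite{Mo}, a vector of $L^2(G^+/\Gamma)$ fixed by $\lambda(\R_{>0})$ is fixed by $G^{nc}$. Compact linear groups are algebraic, so the Zariski dense group $\Gamma$ has dense image in the compact group $G^+/G^{nc}$. Such a vector is therefore constant, and the flow is ergodic. Hence almost every point has a dense orbit as $s\to0$. There are only countably many $\lambda$.
\end{proof}

Fix such a $u$. Let $X\to S$ be a smooth morphism with an action of $G$ over $S$, and let $\rho:P\to X$ be a smooth equivariant surjection over $S$. Put $\sigma(b)=\rho(\Pi(b))$. We call the points $g\sigma(b)$ with $g\in G^+$ the {\it real points} of $X$.

For a closed subset $Z\subset X$, let $\cZ_\lambda\subset X\times\C$ be the Zariski closure of
\[\{(\lambda(s)uz,s)\mid z\in Z,\ s\in\C^\times\}.\]
Its fibre over $s\ne0$ is $\lambda(s)uZ$. Let $Z_\lambda$ be its fibre over $0$. If $Z$ is irreducible, then $Z_\lambda$ is empty or of pure dimension $\dim Z$. If $Z'\subsetneq Z$ is closed, it follows that $Z'_\lambda$ contains no component of $Z_\lambda$.

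\begin{thm}\label{criterion}
Let $Z\subset X$ be closed and irreducible, $Z'\subsetneq Z$ closed, and $\lambda$ admissible. Suppose that $Z_\lambda\setminus Z'_\lambda$ contains a real point $g_0\sigma(b_0)$, with $b_0\in U$ Hodge generic. Suppose that $W=\rho^{-1}(Z_\lambda)$ satisfies \eqref{broad} at $(b_0,g_0)$. Then $\gamma\sigma(b)\in Z\setminus Z'$ for some $b\in U$ and $\gamma\in\Gamma$.
\end{thm}

\begin{proof}
The analytic set
\[M=\{(b,g,s)\in U\times G\times\C\mid(g\sigma(b),s)\in\cZ_\lambda\}\]
has pure dimension $\dim W+1$. By Lemma \ref{excess}, the fibre of the projection $M\to G\times\C$ at $(b_0,g_0,0)$ has dimension at most $c=\dim M-\dim(G\times\C)$. Cut $M$ by $c$ general hyperplanes through this point. We get a germ of dimension at least $\dim(G\times\C)$ on which the projection is finite. So the projection sends every neighbourhood of $(b_0,g_0,0)$ in $M$ onto a neighbourhood of $(g_0,0)$.

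Choose a neighbourhood on which $(g\sigma(b),s)\notin\cZ'_\lambda$. By Lemma \ref{ergodic}, it contains a point $(b,\lambda(s)u\gamma,s)$ with $s>0$ and $\gamma\in\Gamma$. Then $\lambda(s)u\gamma\sigma(b)\in\lambda(s)u(Z\setminus Z')$, as required.
\end{proof}

\section{Non-emptiness: the compact dual}

We prove Theorem \ref{bezout}. We use Kleiman's theorem \cite{Kl} that a general translate of a subvariety of $\Dc$ meets a given subvariety properly.

\subsection{Sufficiency}
Assume (2). Let $Z\subset S\times\Dc$ be closed and irreducible, with general fibre of class $\beta$. After a finite \'etale cover of $S$, some component of the preimage of $Z$ still satisfies (2), by linearity. So we may use Section 2, with $X=S\times\Dc$ and $\sigma(b)=(b,\Phi(b))$. Fix $U$, a closed $Z'\subsetneq Z$, and any admissible $\lambda$.

Step 1: we choose a component of the limit. The homology of $C$ is spanned by products of Schubert varieties. So there is a subvariety $C'=\prod C'_i$ of $C$ with $\dim C'_i=k_i$ and $\beta\cdot[C']\ne0$. A general fibre of $Z$ therefore meets every translate $gC'$. By compactness of $C'$, so does every fibre of $Z$, and then every fibre of $Z_\lambda$.

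For each component $Y$ of $Z_\lambda$, the set of $(b,g)$ with $Y_b\cap gC'\ne\emptyset$ is closed in the irreducible variety $S\times G$. Hence there is one component $Y$ with
\begin{equation}\label{meets}
Y_b\cap gC'\ne\emptyset\qquad\text{for all }b\in S,\ g\in G.
\end{equation}
In particular, the open subset $Y\cap(U\times D)$ of $Y$ is non-empty. All its points are real.

Step 2: we check \eqref{broad}. Let $Y_I$ be the image of $Y$ in $S\times\Dc_I$. By \eqref{meets}, its fibres over $S$ have codimension at most $\sum_{i\in I}k_i\le\mu_I$ in $\Dc_I$. At a general point, the maps $Y\to Y_I\to S$ are submersions. So the map
\[\psi_I:Y|_U\to\Dc_I\times\Dc_I,\qquad(b,x)\mapsto(\Phi_I(b),x_I)\]
has rank at least $\mu_I+(\dim\Dc_I-\mu_I)=\dim\Dc_I$ there.

Choose a point $g_0\sigma(b_0)$ of $Y\cap(U\times D)$, with $g_0\in G^+$, at which this holds for all $I$. By Baire's theorem we may also require that it is a smooth point of $Z_\lambda$, that it lies outside $Z'_\lambda$, and that $b_0$ is Hodge generic.

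Put $W=\rho^{-1}(Z_\lambda)$. Near $(b_0,g_0)$, the map $\rho$ sends the fibre of $f_I|_W$ into a fibre of $\psi_I$, which has dimension at most $\dim Y-\dim\Dc_I$. On the locus where $g_I$ is fixed, the non-empty fibres of $\rho$ have dimension
\[(\dim G-\dim\Dc)-(\dim G_I-\dim\Dc_I).\]
The sum of these two numbers is $\dim W-\dim G_I$. This is \eqref{broad}.

Theorem \ref{criterion} now gives a solution in $Z\setminus Z'$ over $U$, which proves the last assertion of Theorem \ref{bezout}. Any effective cycle of class $\beta$ has a component satisfying (2). Taking its product with $S$ gives (1).

\subsection{Necessity}
Suppose that (2) fails. Write $\beta$ as a sum, with repetitions, of classes of Schubert varieties $\Xi=\prod\Xi_i$. Each $[\Xi]|_C$ is effective or zero, and lies in the K\"unneth component with $k_i=\codim\Xi_i$. Effective classes cannot cancel. So each $\Xi$ falls in one of the two cases below. In both we find a translate of $\Xi$ which misses $\Gamma\Phi(\tilde S)$, and the sum of these translates violates (1).

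Suppose that $\sum_{i\in I}k_i>\mu_I$ for some $I$. The projection of $\Gamma\Phi(\tilde S)$ to $\Dc_I$ is a countable union of manifolds of dimension $\le\mu_I$. Almost every translate of $\Xi_I$ misses it.

Suppose that $[\Xi]|_C=0$. We use an argument of Huckleberry and Wolf \cite{HW}. Take an Iwasawa decomposition $G^+=A_0N_0K$ and a Borel subgroup $B_0\supset A_0N_0$ of $G$. Translate $\Xi$ so that it is $B_0$-stable. If $\Xi$ met $D=A_0N_0C$, it would meet $gC$ for all $g$ in the dense subset $B_0K_\C$ of $G$. Kleiman's theorem would then give $[\Xi]|_C\ne0$. So $\Xi$ misses $D$. \qed

\section{Non-emptiness: periods with derivatives}

In this section $G$ is $Sp(H,Q)$ or $SO(H,Q)$, with Lie algebra $\fg$.

\subsection{Some preparation}
The equations $Q(\varphi x,\varphi y)=Q(x,y)$ are submersive at injective $\varphi$, so $X_E$ is smooth over $S$. By Witt's theorem, $\Aut(H,Q)$ is transitive on its fibres.

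To prove Theorem \ref{index}, we may pass to a finite \'etale cover with monodromy in $G^+$, and to a component of the preimage of $Z$. Restriction to $E$ is then a smooth map $\rho:P\to X_E$. Its image $X$ is open, and the $\Gamma$-translates of $X$ cover $X_E$, because $\Gamma$ meets every component of $\Aut(H,Q)$. We replace $Z$ by a non-empty intersection $\gamma Z\cap X$, and $\Gamma$ by $\Gamma\cap G^+$. We are now in the setting of Section 2.

If $k=0$, the theorem follows from the Zariski density of $\Gamma$. So assume $k\ge1$, and put
\[\ell=k+\eps.\]
Fix $U$ as in Section 2, with $\kappa_E\ge\ell$ on $U$. Then $2\ell\le\dim L_b<N$. It follows that $\fg$ is simple, since $N\ge5$ in the orthogonal case. The split torus $T$ has dimension $\min(p,q)$. This number is $N/2$ in the symplectic case, and at least $\ell$ in the orthogonal case. In both cases
\begin{equation}\label{rank}
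\dim T>k,
\end{equation}
and every nonzero cocharacter of $T$ is admissible.

The fibres of $X$ are not compact, so a limit $Z_\lambda$ could be empty. Inequality \eqref{rank} lets us avoid this.

\begin{lem}\label{limit}
For some admissible $\lambda$, the limit $Z_\lambda$ dominates $S$.
\end{lem}

\begin{proof}
Let $x\in uZ$ lie over $b\in S$. Since $X$ is smooth, the non-empty closed set $\{t\in T(\C)\mid tx\in uZ\}$ has codimension at most $k$. By \eqref{rank} it contains a closed curve. A branch of this curve at infinity has the form
\[t(s)=\lambda(s)^{-1}t_0(s),\]
where $\lambda\ne0$ is a cocharacter and $t_0$ is a holomorphic map from a disc around $0$ to $T(\C)$. Then $t_0(s)x\in\lambda(s)uZ$ for $s\ne0$, so $t_0(0)x\in Z_\lambda$.

Thus the images in $S$ of the countably many $Z_\lambda$ cover the image of $Z$. One of them must be Zariski dense.
\end{proof}

For $J\in\Gr(\ell,H)$ put
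\[\fn_J=\{A\in\fg\mid A(H)\subset J\}.\]
An element of $\fn_J$ kills the $Q$-orthogonal complement $J^\perp$. Under the identification of $\fg$ with $\Sym^2H$ or $\Lambda^2H$, the subspace $\fn_J$ is $\Sym^2J$ or $\Lambda^2J$. So these subspaces form a vector bundle on $\Gr(\ell,H)$.

\begin{lem}\label{transverse}
Let $\cJ\subset\Gr(\ell,H)$ be a non-empty closed $G$-stable subvariety, and let $\ft\subset\fg$ be a linear subspace of codimension $k$. Then $\fn_J+\ft=\fg$ for some $J\in\cJ$.
\end{lem}

\begin{proof}
View $\nu\in\fg^*$ as a symmetric or alternating form on $H$. It annihilates $\fn_J$ exactly when $\nu|_J=0$. Put $\cJ_\nu=\{J\in\cJ\mid\nu|_J=0\}$. We claim that
\begin{equation}\label{codim}
\dim\cJ_\nu\le\dim\cJ-k\qquad\text{for all }\nu\ne0,
\end{equation}
where $\dim\emptyset=-\infty$. The classes $[\nu]$ for which this fails form a closed $G$-stable subset of $\PP(\fg^*)$. So it is enough to treat the unique closed orbit $O\subset\PP(\fg^*)$. By homogeneity of $O$, it is enough to show that for each $J$ the set $O_J=\{[\nu]\in O\mid\nu|_J=0\}$ has codimension at least $k$ in $O$.

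In the symplectic case, $O\cong\PP(H)$ consists of the forms $Q(x,\cdot)^2$. Here $O_J=\PP(J^\perp)$ has codimension $\ell=k$.

In the orthogonal case, $O$ consists of the forms $Q(x,\cdot)\wedge Q(y,\cdot)$, where $x,y$ span a $Q$-isotropic plane. It has dimension $2N-7$, and $O_J$ consists of the planes that meet $J^\perp$ nontrivially. Since $\dim J^\perp>N/2$, the space $J^\perp$ is not totally isotropic, so its isotropic lines form a variety of dimension $N-\ell-2$. Each isotropic line lies in a family of isotropic planes of dimension $N-4$. Hence $O_J$ has codimension at least $\ell-1=k$. This proves \eqref{codim}.

The annihilator of $\ft$ gives a projective space of dimension $k-1$. By \eqref{codim}, the corresponding sets $\cJ_\nu$ cannot cover $\cJ$.
\end{proof}

\subsection{Real points}
The set of real points of $X$ is only real analytic. We show that it contains complex algebraic subvarieties, in enough directions to meet any subvariety of codimension $k$.

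\begin{prop}\label{real}
Let $Y\subset X$ be locally closed, irreducible, dominant over $S$, and of codimension $k$. Let $U'$ be a dense subset of $U$. Then $Y$ contains a real point over $U'$.
\end{prop}

\begin{proof}
Shrink $Y$ so that it is smooth over $S$. For $A\in\fn_J$ with $\det(1-A)\ne0$, let
\[c(A)=(1+A)(1-A)^{-1}\]
be the Cayley transform. It preserves $Q$. For fixed $J$ these $A$ form a connected set containing $0$, so $c(A)\in G$. Consider the morphism
\[\Psi(x,J,A)=(c(A)x,J)\in X\times\Gr(\ell,H),\]
defined on the smooth variety of triples with $x\in Y$ and $A$ as above. Let $\cU$ be the image of the locus where $\Psi$ is a submersion. It is Zariski open. Let $\Delta$ be its complement.

Call $(g\sigma(b),gJ)$ a {\it real pair} if $b\in U'$, $g\in G^+$, and $J\subset L_b$ is an $\ell$-plane with $h|_J=0$.

Step 1: $\cU$ contains a real pair. Suppose instead that all real pairs lie in $\Delta$.

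The $h$-isotropic $\ell$-planes are Zariski dense in $\Gr(\ell,L_b)$. Indeed, let $L'$ be a complement to the radical of $h|_{L_b}$. It contains such a plane, because $\kappa_E(b)\ge\ell$. The unitary group of $L'$ is Zariski dense in $GL(L')$, so such planes are Zariski dense in $\Gr(\ell,L')$. The graph of any linear map from one of them to the radical is again isotropic, and this gives density in $\Gr(\ell,L_b)$.

The group $G^+$ is Zariski dense in $G$, and $U'$ is dense in $U$. Hence
\[(g\sigma(b),gJ)\in\Delta\qquad\text{for all }g\in G,\ b\in U,\ J\in\Gr(\ell,L_b).\]

The space $L_b$ depends antiholomorphically on $b$. On a ball $U_1\subset U$, choose an antiholomorphic family of $\ell$-planes $J(b)\subset L_b$. The map
\[(b,b')\mapsto(g\sigma(b),gJ(b'))\]
is holomorphic in $b$ and antiholomorphic in $b'$, and it sends the diagonal into $\Delta$. By the identity theorem, it sends all of $U_1\times U_1$ into $\Delta$.

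Now fix $J_0=J(b')$, and continue analytically in $b$ along loops in $S$. We get $(g\gamma\sigma(b),gJ_0)\in\Delta$ for all $\gamma$ in the monodromy group, hence for all $\gamma\in G$. If $\cJ$ is the closure of $GJ_0$, this says that
\begin{equation}\label{all}
X_b\times\cJ\subset\Delta\qquad\text{for all }b\in U_1.
\end{equation}

Take $x\in Y$ over $U_1$. Since $Y$ is smooth over $S$ and $G$ is transitive on the fibres of $X$, the map $\fg\to T_xX/T_xY$ is onto. Apply Lemma \ref{transverse} to its kernel $\ft$. We get $J\in\cJ$ with $\fn_Jx+T_xY=T_xX$. Then $\Psi$ is a submersion at $(x,J,0)$, so $(x,J)\in\cU$. This contradicts \eqref{all}.

Step 2: a real pair in $\cU$ gives a real point of $Y$. Let $(x_0,J)\in\cU$ be a real pair, with $x_0=(b,\varphi)$. Then $x_0=c(A)x$ for some $x\in Y$ and $A\in\fn_J$. Since $G^+$ preserves $h$, we have
\[Q(J,\bar J)=0,\qquad Q(\varphi(E_b),\bar J)=0.\]
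So the complex conjugate $\bar A\in\fn_{\bar J}$ kills both $J$ and $\varphi(E_b)$. The first fact gives $\bar AA=0$, and by conjugation $A\bar A=0$. The second gives $c(\bar A)x_0=x_0$.

Thus $c(A)$ commutes with its conjugate $c(\bar A)$, and their product is real. The product lies in $G^+$, by connectedness of the set of allowed $A$. Hence
\[x=c(A)^{-1}x_0=\big(c(A)c(\bar A)\big)^{-1}x_0\]
is a real point of $Y$ over $b\in U'$.
\end{proof}

\subsection{Main theorem}
\begin{proof}[Proof of Theorem \ref{index}]
Let $Z'\subsetneq Z$ be closed. By Lemma \ref{limit}, some $Z_\lambda$ has a component which dominates $S$. Remove $Z'_\lambda$ from this component, and call the result $Y$. It has codimension $k$. Let $U'$ be the set of Hodge generic points of $U$ at which $d\Phi$ has rank $\mu$. Proposition \ref{real} gives a real point $g_0\sigma(b_0)\in Y$ with $b_0\in U'$.

It remains to check \eqref{broad} for $W=\rho^{-1}(Z_\lambda)$. There is only one simple factor. For $I=\emptyset$ there is nothing to prove. For $I=\{1\}$, the fibre of $f_I$ at $(b_0,g_0)$ has dimension
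\[\dim S-\mu\le\dim S-k=\dim W-\dim G.\]
Theorem \ref{criterion} gives a $\Gamma$-solution in $Z\setminus Z'$ over $U$.
\end{proof}

\section{Periods of hypersurfaces}

Let $m\ge3$ and $d\ge m+2$. By Beauville \cite{Be}, the monodromy group $\Gamma$ of $B$ has finite index in $\Aut(H_\Z,Q)$. For even $m$ it contains the Picard--Lefschetz reflections, and $Q$ is indefinite. So $\Gamma$ is a lattice in $\Aut(H_\R,Q)$, and it is Zariski dense in $\Aut(H,Q)$ by Borel's density theorem. Theorem \ref{index} therefore applies with this $\Gamma$.

\begin{lem}\label{numbers}
At every point of $B$ we have $\kappa_{F^r}\ge\mu$ for $3\le r\le m$, and $\kappa_{F^r}\ge\mu+1$ for $4\le r\le m$. For any line subbundle $E$ we have $\kappa_E\ge\mu+\eps$.
\end{lem}

\begin{proof}
Let $R$ be the Jacobian ring of a smooth form, and put $h_i=\dim H^{i,m-i}$. By Griffiths \cite{Gr}, we have $h_i=\dim R_{(i+1)d-m-2}$, and $d\Phi$ has rank $\mu=\dim R_d$ everywhere.

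The Hilbert series $(1+t+\dots+t^{d-2})^{m+2}$ of $R$ is symmetric and unimodal, of degree $\tau=(m+2)(d-2)$. For $1\le i\le m-1$ we have $d\le(i+1)d-m-2\le\tau-d$. Hence
\[h_0=h_m\ge1,\qquad h_i\ge\mu\quad(1\le i\le m-1).\]

The $h$-orthogonal complement of $F^r$ is $\bigoplus_{i<r}H^{i,m-i}$. So $\kappa_{F^r}$ is nondecreasing in $r$, and
\[\kappa_{F^3}=\min(h_0+h_2,h_1),\qquad\kappa_{F^4}=\min(h_0+h_2,h_1+h_3).\]
This gives the first two assertions.

For a line subbundle, $\kappa_E\ge\min(p,q)-1$. If $m$ is odd, then $p=q\ge h_0+h_1\ge\mu+1$. If $m$ is even, then $\min(p,q)\ge\min(h_0+h_2+h_4,h_1+h_3)\ge\mu+2$.
\end{proof}

The existence statement in Theorem \ref{hyp} follows at once from Theorem \ref{index} and Lemma \ref{numbers}.

\begin{cor}\label{dual}
Let $m\ge5$ and $d\ge m+2$. Every closed irreducible $Z\subset B\times\Dc$ which dominates $B$ and has codimension $\le\mu$ has dense $\Gamma$-solutions over $B$. In particular, $\Phi(\tilde B)$ meets every closed subvariety of $\Dc$ of codimension $\le\mu$.
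\end{cor}

\begin{proof}
Put $r=\lfloor m/2\rfloor+1$. A flag in $\Dc$ is determined by its part inside $F^r$, so there is a smooth surjection $X_{F^r}\to B\times\Dc$. By Lemma \ref{numbers}, $\kappa_{F^r}\ge\mu+\eps$. Apply Theorem \ref{index} to a component of the preimage of $Z$.
\end{proof}

\begin{rem}
In Theorem \ref{hyp}, dominance can be weakened. Let $S$ be the smooth locus of the closure of the image of $Z$ in $B$, and suppose only that $S$ has the same connected monodromy group as $B$. The codimension of $Z|_S$ in $X_E|_S$ is at most $\mu-\codim S$. This is at most the rank of $d\Phi$ on $S$. Theorem \ref{index}, with $\Gamma$ still the monodromy group of $B$, gives dense solutions over $S$.
\end{rem}

\begin{rem}
Theorem \ref{index} does not require arithmetic monodromy, if one takes $\Gamma=\Aut(H_\Z,Q)$. Consider smooth anticanonical hypersurfaces in a projective manifold with very ample anticanonical bundle, as in \cite{CHLY}. The monodromy on vanishing cohomology is finite or Zariski dense in $\Aut(H,Q)$ \cite[\S4.4]{D2}, and the theorem applies in the second case. For CY threefolds and $E=F^3$, we have $\kappa_E=\dim H^{2,1}\ge\mu$. So the only numerical condition left is $k\le\mu$.
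\end{rem}

\section{Sharpness of the bounds}

\begin{prop}\label{sharp}
Suppose that $h$ is nondegenerate on $E_{b_0}$, with signature $(e_+,e_-)$, and that $e_+\ge1$ and $q\ge2$. Then there is a closed irreducible $Z\subset X_E$, dominant over $S$ and of codimension at most $p-e_++1$, with no $\Aut(H_\R,Q)$-solution over a neighbourhood of $b_0$. The same holds with $h$ replaced by $-h$.
\end{prop}

In this situation $\kappa_E(b_0)=\min(p-e_+,q-e_-)$. So if $h$ is indefinite on $E_{b_0}$ and $p,q\ge2$, density fails in some codimension $\le\kappa_E(b_0)+1$.

\begin{proof}
On a Zariski neighbourhood of $b_0$, choose an algebraic subbundle $E^+\subset E$ of rank $e_+$ which is positive definite at $b_0$. Choose a negative definite subspace $\Lambda\subset H$ of dimension $q$, defined over $\R$ if $m$ is even. Consider the locus
\[\{(b,\varphi)\mid\varphi(E^+_b)\cap\Lambda\ne0\}.\]
It is the degeneracy locus of a map $E^+\to H/\Lambda$ between bundles of ranks $e_+$ and $p$. So its components have codimension at most $p-e_++1$.

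The locus meets every fibre. Indeed, for $0\ne x\in E^+_b$ there is $0\ne y\in\Lambda$ with $Q(y,y)=Q(x,x)$, and Witt's theorem gives $\varphi$ with $\varphi(x)=y$. Let $Z$ be the closure of a dominant component. For $b$ near $b_0$ and real $\gamma$, the space $\gamma\Pi(b)E^+_b$ is positive definite, so it meets $\Lambda$ only in $0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{hyp}]
Let $d=m+2$ and $E=F^2$. Choose the sign of $h$ so that the line $H^{0,m}$ is positive. The orthogonal complement of $E$ is $H^{0,m}\oplus H^{1,m-1}$, so $p-e_+=1$. Also $e_+\ge h_2\ge1$ and $q\ge h_1\ge2$. Proposition \ref{sharp} gives the required $Z$.
\end{proof}

The next examples concern CY hypersurfaces and show that the other restrictions are needed.

\begin{exm}
The bound $\mu$ cannot be raised. The image of $\tilde B$ under $b\mapsto[\Pi(b)\Omega]\in\PP(H)$ is a countable union of manifolds of dimension $\le\mu$. So almost every choice of $\mu+1$ periods, over cycles with complex coefficients, has no common zero.
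\end{exm}

\begin{exm}
For quintic threefolds, a first order system may have no solution at all. Let $\Lambda\subset H$ be a Lagrangian subspace defined over $\R$. The condition $\dim(\varphi(F^2)\cap\Lambda)\ge2$ has codimension $3$ in $X_{F^2}$. It has no solution, because $h$ vanishes on $\Lambda$ and has signature $(1,101)$ on $F^2$, up to sign. Thus Corollary \ref{dual} fails for $m=3$.
\end{exm}

\begin{exm}
The term $\eps$ is needed for sextic fourfolds. Choose the sign of $h$ so that $H^{3,1}$ is negative, and let $\xi$ be a real negative vector. Near $b_0$, take an algebraic subbundle $E^-\subset F^3$ with $E^-_{b_0}=H^{3,1}$. The $\mu$ equations $Q(\xi,\varphi(E^-_b))=0$ can be satisfied in each fibre of $X_{F^3}$. They have no solution near $b_0$, because the orthogonal complement of $E^-_b\oplus\overline{E^-_b}$ is positive definite there.
\end{exm}

\begin{rem}
For $m\ge4$ and derivatives of order greater than $m-3$, we have shown that density fails. We have not decided whether every consistent system of codimension $\le\mu$ still has a solution somewhere. For even $m\ge6$, we have also not decided the case of order $m-3$ and codimension exactly $\mu$.
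\end{rem}

\section{An application to the ring of periods}

Let $m\ge3$ and $d=m+2$, and let $\C[a]$ be the polynomial ring in the coefficients of the form. A {\it period} is a function $\gs=\xi(\Pi\Omega)$ on $\tilde B$, with $\xi\in H^*$. Let $\mathcal A$ be the ring of holomorphic functions on $\tilde B$ generated by $\C[a]$ and the periods.

\begin{thm}[Nullstellensatz]
Let $f,f_1,\dots,f_k\in\mathcal A$ with $k\le\mu$. Suppose that $f$ vanishes at every common zero of $f_1,\dots,f_k$ in $\tilde B$. Then
\[c\,f^j\in(f_1,\dots,f_k)\]
for some $j\ge1$ and some nonzero $c\in\C[a]$.
\end{thm}

\begin{proof}
Let $H_0=\{y\in H\mid Q(y,y)=0\}$, which is all of $H$ for odd $m$. Evaluation at $\Omega$ identifies $X_{F^m}$ with $B\times(H_0\setminus0)$. Lift $f$ and the $f_i$ to $\C[a]\otimes\C[H_0]$.

Take a component of the zero set of the lifted $f_i$ which dominates the space of forms. Its codimension is at most $\mu<\dim H_0$, so it meets $X_{F^m}$. By Theorem \ref{index} and Lemma \ref{numbers}, the solutions are Zariski dense in it, so the lift of $f$ vanishes on it. Now apply Hilbert's Nullstellensatz over the field $\C(a)$, clear denominators, and map to $\mathcal A$.
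\end{proof}

Finally we return to the operators of \cite{CHLY}. With a single operator, there is no restriction on the order.

\begin{thm}
Let $\delta$ be a differential operator with coefficients in $\C[a]$ which does not kill all periods. Let $\gs_1,\dots,\gs_\mu$ be linearly independent periods, and let $c_1,\dots,c_\mu\in\C[a]$. Then the set
\[\{b\in\tilde B\mid\delta\gs_i(b)=c_i(b),\ 1\le i\le\mu\}\]
has dense image in $B$. In particular, $(\delta\gs_1,\dots,\delta\gs_\mu):\tilde B\to\C^\mu$ is surjective.
\end{thm}

\begin{proof}
The Gauss--Manin derivative $\delta\Omega$ is a nonzero algebraic section of $\cH$. Let $S\subset B$ be the complement of its zero locus $\cN(\delta)$, and let $E$ be the line bundle it spans over $S$. The monodromy group of $S$ is that of $B$. Write $\gs_i=\xi_i(\Pi\Omega)$, so that $\delta\gs_i=\xi_i(\Pi\,\delta\Omega)$.

The fibre of $X_E$ at $b$ is the set of $y\ne0$ with $Q(y,y)=Q(\delta\Omega,\delta\Omega)(b)$. The equations $\xi_i(y)=c_i(b)$ define an affine subspace of $H$ of dimension $N-\mu>N/2$. This subspace meets the fibre. That is clear for odd $m$. For even $m$, the function $Q(y,y)$ is nonconstant on the subspace, so each of its level sets there has positive dimension.

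The equations therefore cut out a subset of $X_E$ with a dominant component of codimension $\le\mu$. Apply Theorem \ref{index} and Lemma \ref{numbers}.
\end{proof}

For example, any $101$ linearly independent periods of the quintic threefold take any prescribed values simultaneously, and they do so over a dense set of smooth quintics.

\end{document}
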